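\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\res}{\operatorname{res}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rad}{\operatorname{rad}}
\title[Arithmetic monodromy of the KZ equations]
{Arithmeticity of the monodromy of the Knizhnik--Zamolodchikov equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
The monodromy group of the Knizhnik--Zamolodchikov (KZ) equation with
values in an irreducible representation of $S_N$ is studied for
rational values of the parameter. Suppose that its denominator is not
$6$ and exceeds twice the number of rows of the Young diagram. We
prove that every irreducible constituent of the monodromy either is a
space of conformal blocks or has arithmetic image. This extends
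Venkataramana's theorem on the Burau representation to the Jones
representations and their $SU(n)$ analogues. The proof combines the
modular branching rules with Margulis superrigidity.
\end{abstract}

\maketitle

\section{Introduction}

Let $\lambda$ be a Young diagram with $N$ boxes and $W^\lambda$ the
corresponding irreducible representation of $S_N$. The {\em
Knizhnik--Zamolodchikov equation}
\begin{equation}\label{KZ}
\partial_i\psi=m\sum_{j\ne i}\frac{s_{ij}+1}{z_i-z_j}\,\psi,
\qquad i=1,\dots,N,
\end{equation}
for a $W^\lambda$-valued function $\psi$ is $S_N$-equivariant, so the
braid group $B_N$ acts on its solutions. When $m$ is a positive
integer the solutions are polynomials. Felder and Veselov \cite{FV}
expressed them by integrals, found a basis with integer coefficients
and studied the pairing between the solutions with parameters $m$ and
$-m$.

For non-integer rational $m$ the solutions are multivalued, and
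integrality and duality become restrictions on the monodromy. Braids
preserve a lattice over $\mathbb Z[e^{2\pi im}]$, and they preserve a
Hermitian form on each irreducible constituent. The basic question is
whether these restrictions determine the monodromy group up to finite
index, that is, whether this group is arithmetic. The KZ local systems
with rational $m$ are of geometric origin (see \cite{BF} and
references therein), so this is a case of a question of Griffiths and
Schmid \cite{GS}. As far as we know, previous positive answers concern
only the reflection representation, its exterior powers and a few
small cases. The main result of this paper is a positive answer for
all constituents other than conformal blocks, provided the denominator
of $m$ is large compared with the number of rows.

To state it, let $d$ be the denominator of $m$, and put
$q=e^{2\pi im}$, $K=\mathbb Q(q)$. Throughout the paper we fix an
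integer $n$ and assume that
\begin{equation}\label{range}
n\ge2,\qquad d>2n,\qquad d\ne6,
\end{equation}
and all Young diagrams have at most $n$ rows. There is no restriction
on $N$. The monodromy factors through the Hecke algebra $H_N$, the
quotient of $KB_N$ by the relations $(\sigma_j-q)(\sigma_j+1)=0$ on
the standard generators. It is the complexification of the Specht
module $S^\lambda$ or of the dual Specht module, see
\cite[Section 6]{GGOR}. Its composition factors are simple modules
$D^\mu$ with $\mu$ dominating $\lambda$.

For a diagram $\mu$ with exactly $h$ rows put
\[
\chi(\mu)=\mu_1-\mu_h+h .
\]
We call $\mu$ and $D^\mu$ {\em admissible} if $\chi(\mu)\le d$. The
admissible modules are Wenzl's representations \cite{W}, which
describe the $SU(h)$ conformal blocks of level $d-h$. Their number is
bounded independently of $N$, while the number of all diagrams grows
like $N^{n-1}$.

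We regard linear groups over $K$ as linear groups over $\mathbb Q$.
Such a group is {\em arithmetic} if it is commensurable with the group
of integer points of its Zariski closure.

\begin{thm}\label{t-main}
If $\mu$ is not admissible, then the image of $B_N$ in $GL(D^\mu)$ is
arithmetic. If moreover $\mu$ is not a hook, or if $\mu=(N-1,1)$, then
this image is commensurable with the group of integer points of the
special unitary group $SU(D^\mu)$.
\end{thm}

For the other hooks $D^\mu$ is, up to a character, an exterior power
of $D^{(N-1,1)}$. The monodromy of \eqref{KZ} need not be semisimple,
and our second theorem takes this into account. Let $\mathcal C_N$ be
the class of finite-dimensional $H_N$-modules all of whose composition
factors are $D^\mu$ with $\mu$ having at most $n$ rows.

\begin{thm}\label{t-KZ}
Let $M\in\mathcal C_N$, and let $\Gamma_0\subset GL(M)$ be the image of
the group of braids acting trivially on all admissible composition
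factors of $M$. Then $\Gamma_0$ is arithmetic. In particular, the whole
monodromy group of the KZ equation \eqref{KZ} is arithmetic if
$2\lambda_1\ge N+d-1$.
\end{thm}

The last statement follows from the first, because under this
inequality the only admissible diagram dominating $\lambda$ is $(N)$,
and $B_N$ has finite image on $D^{(N)}$. For $n=2$ the theorems apply
to the Jones representations at all roots of unity of order $d\ge5$,
$d\ne6$, and the inequality reads $\lambda_1-\lambda_2\ge d-1$.

The two theorems are proved together by induction on $N$. The
branching rules give a summand of the restriction of $D^\mu$ to
$B_{N-1}$ with simple head and socle. We show that the Zariski closure
of the corresponding group $\Gamma_0$ contains all traceless maps from
this head to this socle. By superrigidity a lattice of such maps is
realised by actual braids. From it we produce a full group of
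transvections, and this forces arithmeticity.

The closest earlier result is Venkataramana's theorem \cite{V3} that
the Burau representation, which is the case $\lambda=(N-1,1)$, has
arithmetic image for $N>2d$. The case $d=2$ is due to A'Campo
\cite{A}. For small $N$ there are non-arithmetic examples, see
\cite{DM,Mc}. We follow \cite{V3} in looking for unipotent elements in
non-semisimple restrictions, and Section \ref{s-Burau} adapts an
argument from that paper. Lemma \ref{l-transv} is in the spirit of
\cite{V1}. The Zariski closures were found for admissible modules by
Freedman, Larsen and Wang \cite{FLW} and for generic $q$ by Marin
\cite{Marin}. Our use of the two eigenvalues of $\sigma_j$ comes from
\cite{FLW}, and the coordinate algebra in Lemma \ref{l-Peirce} is the
one from the theory of root-graded Lie algebras \cite{BM}. We do not
decide whether the images on the conformal blocks themselves are
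arithmetic.

\section{Specht modules at roots of unity}

\subsection{Hecke modules}
Let $K_0$ be the real subfield of $K$. By \eqref{range},
$K_0\ne\mathbb Q$ and $-q$ has order at least $5$. We recall some
standard facts \cite{DJ}. The modules $D^\mu$ are absolutely
irreducible, $H_j$ is semisimple for $j<d$, and the restriction of
$S^\lambda$ to $H_{N-1}$ is filtered by Specht modules of subdiagrams.
Hence restriction takes $\mathcal C_N$ to $\mathcal C_{N-1}$. A module
in $\mathcal C_N$ does not contain the sign representation
$\sigma_j\mapsto-1$ of $H_{n+1}$. We call $\sigma_j\mapsto q$ the
trivial representation.

Every module contains a $B_N$-invariant lattice, and the determinants
of braids are roots of unity. The characters of Specht modules take
complex conjugate values on inverse braids. The same is then true for
$D^\mu$, since the decomposition matrix is unitriangular. So $D^\mu$
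has a non-degenerate invariant Hermitian form $(\ ,\ )$ over $K$,
which we take to be linear in the first argument.

The module $E=D^{(N-1,1)}$ is the irreducible Burau representation.
Each $\sigma_j$ has a one-dimensional $(-1)$-eigenspace $Kv_j$ in $E$.
The dimension of $E$ is $N-2$ if $d$ divides $N$, and $N-1$ otherwise.
By a {\em twist} of a representation we mean its tensor product with a
character of $B_N$. If $\mu$ is a hook, then $D^\mu$ is a twist of an
exterior power of $E$, cf.\ \cite{J}.

\subsection{Branching rules}
Let $\theta_j=(\sigma_1\cdots\sigma_{j-1})^j$, a central element of
$B_j$. On any module its eigenvalues are roots of unity. We write
$\nu_j$ for the logarithm of its unipotent part. The Jucys--Murphy
element $L_N=q^{1-N}\theta_N\theta_{N-1}^{-1}$ commutes with
$H_{N-1}$. For $i\in\mathbb Z/d$ let $\res_iM$ be its generalised
eigenspace in $M$ with eigenvalue $q^i$. The restriction of
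$D^\lambda$ to $H_{N-1}$ is the orthogonal direct sum of the modules
$\res_iD^\lambda$. Different summands have no common composition
factors, since $\theta_{N-1}$ has different eigenvalues on them.

The content $c(A)$ of a box $A$ is its column number minus its row
number, and its residue is $c(A)$ modulo $d$. A removable box $A$ of
residue $i$ is {\em normal} if to each addable box of residue $i$
above $A$ one can assign, injectively, a removable box of residue $i$
lying strictly between the two. The lowest normal box of residue $i$
is called {\em good}. The following is the Hecke algebra version of
Kleshchev's branching rules \cite{Kl}.

\begin{thm}\label{t-branch}\cite{Br,Gr,CR}
Let $\varepsilon$ be the number of normal boxes of residue $i$ in
$\lambda$, and let $P=\res_iD^\lambda$.
\begin{enumerate}
\item[(i)] If $\varepsilon=0$, then $P=0$. Otherwise the head and the
socle of $P$ are both isomorphic to $D^{\lambda-B}$, where $B$ is the
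good box, and $\lambda-B$ has $\varepsilon-1$ normal boxes of residue
$i$.
\item[(ii)] For every normal box $A$ of residue $i$, $D^{\lambda-A}$
is a composition factor of $P$.
\item[(iii)] If $\varepsilon=1$, then $P$ is simple. If
$\varepsilon\ge2$, then $L_N$ is not semisimple on $P$.
\item[(iv)] The module $\res_i^{\varepsilon}D^\lambda$ is semisimple.
For $j\ne i\pm1$ the functors $\res_i\res_j$ and $\res_j\res_i$ are
isomorphic.
\end{enumerate}
\end{thm}

Let $A$ and $A'$ be the highest and the lowest removable boxes of
$\lambda$. There is only one addable box above $A$, and its content
exceeds $c(A)$ by at most $n$. So $A$ is always normal.

\begin{lemma}\label{l-adm}\
\begin{enumerate}
\item[(i)] If $\chi(\lambda)=d+1$ and $\lambda_1>\lambda_2$, then $A$
and $A'$ have the same residue and are the two normal boxes of this
residue. For every other non-admissible $\lambda$ the diagram
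$\lambda-A$ is not admissible.
\item[(ii)] All $\nu_j$ vanish on $D^\lambda$ if and only if $\lambda$
is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In the first case $c(A)=c(A')+d$. The addable boxes above $A'$
have contents in the interval $(c(A'),c(A)+1]$, and none has content
$c(A)$. So $A'$ is normal. For the second statement note that
rectangles are admissible. For any other diagram the removal of $A$
lowers $\chi$ by one if $\lambda_1>\lambda_2$, and does not change it
otherwise.

(ii) We use induction on $N$. If $\lambda$ is not admissible, then by
(i) either the restriction has a non-admissible composition factor, or
$L_N$ is not semisimple. In the second case $\nu_{N-1}\ne0$, because
$\theta_N$ is a scalar.

If $\lambda$ is admissible, its removable boxes have distinct
residues. So the restriction is the direct sum of the $D^{\lambda-B}$
with $B$ normal. The diagram $\lambda-B$ can fail to be admissible
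only if $B=A'$ and $\chi(\lambda)=d$. But then the addable box in the
first row has the same residue as $B$, and $B$ is not normal.
\end{proof}

\subsection{The choice of a summand}
We call $\lambda$ {\em wide} if $\lambda_1>n$. By \eqref{range} every
non-admissible diagram is wide. We call $\lambda$ and $D^\lambda$
{\em basic} if $\lambda$ is wide and is either not a hook or equal to
$(N-1,1)$.

\begin{lemma}\label{l-choice}
Let $\lambda$ be wide and not a hook. There is a residue $i$ such that
$P=\res_iD^\lambda$ has the following properties.
\begin{enumerate}
\item[(i)] Its socle $D^\mu$ is basic, and $\mu$ is not a hook unless
$\lambda$ has two rows.
\item[(ii)] If $\lambda$ is not admissible, then for some $j<N$ the
operator $\nu_j$ does not commute with $H_{N-1}$ on $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
A non-zero nilpotent operator on a simple module is not central. So by
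Lemma \ref{l-adm}, property (ii) holds whenever $P$ has a
non-admissible composition factor.

In two special cases we let $i$ be the residue of $A'$. The first is
$\lambda_1=n+1>\lambda_2$. Then $\lambda$ is admissible, and the
contents of the addable boxes above $A'$ exceed $c(A')$ by at most
$2n<d$. So $A'$ is good and $\mu=\lambda-A'$ is wide. It is a hook only
for $\lambda=(n+1,2)$.

The second is $\lambda=(a,2,1^b)$ with $b\ge1$ and $a\equiv1\bmod d$.
The addable boxes above $A'$ have residues $\pm1$, while
$c(A')=-b-1$ and $2\le b+1<n$. So $A'$ is good. The diagram
$\mu=(a,2,1^{b-1})$ is neither a hook nor admissible, since $a>d$.

In all other cases let $i$ be the residue of $A$, and let $B$ be the
good box. Then $\mu=\lambda-B$ is wide, because we are not in the first
special case. If $\mu$ is a hook, then $\lambda=(a,2,1^b)$ and $B$ is
the box $(2,2)$. Since $A$ has the same residue as $B$, we have
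$a\equiv1$, and therefore $b=0$. This proves (i).

Suppose that $\lambda$ is not admissible. If $\lambda-A$ is not
admissible, then (ii) holds by Theorem \ref{t-branch} (ii). Otherwise
$\chi(\lambda)=d+1$, $\lambda_1>\lambda_2$, $\varepsilon=2$ and $B=A'$.
If the last row of $\lambda$ has more than one box, then
$\chi(\mu)=d+2$ and (ii) holds again.

So let the last row be a single box. As $\lambda$ is not a hook, it has
a third removable box $C$, and $c(A')+2\le c(C)\le c(A)-2$. Hence $C$
is normal and its residue $j$ differs from $i$ and $i\pm1$. By Lemma
\ref{l-adm} (i) the diagram $\lambda-C$ has two normal boxes of residue
$i$, so $\nu_{N-2}\ne0$ on $\res_iD^{\lambda-C}$. This module is a
subquotient of $\res_i\res_jD^\lambda\cong\res_jP$. Thus
$\nu_{N-2}\ne0$ on $P$.

On the other hand $\nu_{N-2}$ vanishes on the semisimple
$H_{N-2}$-module $\res_iP=\res_i^2D^\lambda$. This subspace is not
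contained in $\rad P$, since $\res_iD^\mu\ne0$. If $\nu_{N-2}$ commuted
with $H_{N-1}$, its kernel would be a submodule not contained in
$\rad P$, hence all of $P$. This contradiction proves (ii).
\end{proof}

\begin{corollary}\label{c-basic}
If $D^\lambda$ is basic, then $\dim D^\lambda\ge3$, and no twist of its
dual lies in $\mathcal C_N$. If moreover $\lambda$ is not a hook, then
both eigenspaces of $\sigma_j$ in $D^\lambda$ have dimension at least
$2$.
\end{corollary}

\begin{proof}
A basic Burau module has dimension at least $n+1$, so it contains the
trivial representation of $H_{n+1}$. By Lemma \ref{l-choice} and
induction the same holds for every basic module. The only twist of the
dual which is an $H_N$-module is obtained by replacing $\sigma_j$ with
the transpose of $-q\sigma_j^{-1}$. It contains the sign representation
of $H_{n+1}$.

The last statement is inherited from $D^\mu$ unless $\lambda=(a,2)$
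and $\mu=(a,1)$. In that case the restriction has the two composition
factors $D^{(a,1)}$ and $D^{(a-1,2)}$. The eigenvalue $-1$ occurs in
both, and $q$ occurs at least twice in the first.
\end{proof}

\section{Zariski density}

For each real place $v$ of $K_0$ fix an embedding $K\to\mathbb C$ over
it, and let $M_v$ be the corresponding complexification of a module
$M$. If $V$ is simple, the $\mathbb Q$-group $U(V)$ has
complexification $\prod_vGL(V_v)$. We call $V$ {\em dense} if the
Zariski closure of $B_N$ in $GL(V_v)$ contains $SL(V_v)$ for all $v$.

Let $\pi_j=(q-\sigma_j)/(q+1)$ be the projector onto the
$(-1)$-eigenspace of $\sigma_j$. As $q^2\ne1$, conjugation by
$\sigma_j$ has the same eigenspaces as $\operatorname{ad}\pi_j$.
Therefore {\em every $B_N$-stable subspace of $\End M_v$ is normalised
by all $\pi_j$.}

\subsection{Independence}

\begin{lemma}\label{l-indep}
Let $D,D'\in\mathcal C_N$ be simple, with $D$ basic and dense. In the
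Lie algebra of the Zariski closure of $B_N$ in
$GL(D_v)\times GL(D'_w)$, let $\mathfrak s$ be the simple ideal which
maps onto $\mathfrak{sl}(D_v)$. Suppose that $\mathfrak s$ acts
non-trivially on $D'_w$. Then $w=v$. If in addition $D\ne E$, or the
diagram of $D'$ has at most two rows, then $D'\cong D$.
\end{lemma}

\begin{proof}
Braids act on $\mathfrak s$ by inner automorphisms. Hence
$D'_w=R\otimes U$, where $R$ is a non-trivial irreducible
$\mathfrak s$-module and $U$ is a multiplicity space. The generator
$\sigma_j$ acts as $R(\tilde\sigma_j)\otimes u_j$, with
$\tilde\sigma_j\in SL(D_v)$ proportional to $\sigma_j$. The eigenvalues
of $R(\tilde\sigma_j)$ form a geometric progression with $s+1\ge2$
terms and ratio $-q$, taken at the place $v$. Since $\sigma_j$ has only
two eigenvalues on $D'_w$, it follows that $s=1$ and that all $u_j$ are
scalars. So $\dim U=1$. Comparing the ratios of the two eigenvalues we
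get $w=v$.

Let $a,b$ be the dimensions of the eigenspaces of $\sigma_j$ in $D$.
If $R$ has highest weight $\sum c_k\omega_k$, then
$s=\sum c_k\min(k,a+b-k,a,b)$. Thus $D'$ is a twist of $\Lambda^kD$
with $\min(k,a+b-k,a,b)=1$. If $k=1$, the eigenvalues show that the
twist is trivial and $D'\cong D$. The case $k=a+b-1$ is excluded by
Corollary \ref{c-basic}. In the remaining case $D=E$, by the same
corollary, and $k\ge2$. The only twist of $\Lambda^kE$ which is an
$H_N$-module has $\sigma_1=\sigma_2=-1$ on the vectors divisible by
$v_1\wedge v_2$. This cannot happen if $D'$ has at most two rows.
\end{proof}

\subsection{Maps from the head to the socle}
Let $P$ be a complex vector space and $\mathcal H\subset\End P$ a
unital algebra generated by idempotents $\pi_j$. Suppose that the head
and the socle of $P$ are isomorphic to the same simple module $D$, that
$\dim D\ge3$, and that no $\pi_j$ is scalar on $D$. Let
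\[
J=\Hom_{\mathbb C}(P/\rad P,\operatorname{soc}P)\cong\End D,
\]
and let $J^0\subset J$ be its traceless part. We allow $P=D$. Every
non-zero ideal of $\mathcal H$ contains $J$. Indeed, it contains a
non-zero sub-bimodule annihilated on both sides by the radical. This
sub-bimodule lies in $J$, and $J$ is a simple bimodule.

\begin{lemma}\label{l-Peirce}
Let $\mathfrak s\subset\mathfrak m\subset\mathcal H$ be Lie algebras.
Suppose that $\mathfrak s$ maps isomorphically onto $\mathfrak{sl}(D)$
and acts by zero on the composition factors of $P$ not isomorphic to
$D$. Suppose also that all $\pi_j$ normalise $\mathfrak m$. Then
\begin{enumerate}
\item[(i)] an element of $\mathcal H$ commuting with $\mathfrak m$ is
central in $\mathcal H$;
\item[(ii)] an ideal of $\mathfrak m$ which does not commute with
$\mathfrak s$ contains $J^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
As an $\mathfrak s$-module, $P=(D\otimes U)\oplus P_0$ with $P_0$
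trivial. Let $e\in\mathcal H$ be the projector onto the first summand,
and write $x_{11},x_{10},x_{01},x_{00}$ for the blocks of an operator
$x$. The non-trivial $\mathfrak s$-isotypic components of
$\mathfrak m$ are
\[
\mathfrak{sl}(D)\otimes\mathcal A,\qquad
X=D\otimes\mathcal B,\qquad Y=D^*\otimes\mathcal B',
\]
where $1\in\mathcal A\subset\End U$, $\mathcal B\subset\Hom(P_0,U)$ and
$\mathcal B'\subset\Hom(U,P_0)$. Put $Z=\End D\otimes\mathcal A$.
Commutators of matrix units, such as
$[E_{12}\otimes a,E_{23}\otimes a']=E_{13}\otimes aa'$, give
\[
ZZ\subset Z,\qquad ZX\subset X,\qquad YZ\subset Y,\qquad XY\subset Z.
\]
Hence the operators $x$ satisfying
\begin{equation}\label{blocks}
x_{11}\in Z,\quad x_{10}\in X,\quad x_{01}\in Y,\quad
Xx_{00}\subset X,\quad x_{00}Y\subset Y
\end{equation}
form an associative algebra. We claim that it contains $\pi=\pi_j$.

Since $[\mathfrak s,\pi]\subset\mathfrak m$, we have $\pi_{10}\in X$,
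$\pi_{01}\in Y$ and $\pi_{11}=y+1\otimes t$ with
$y\in\mathfrak{sl}(D)\otimes\mathcal A$. The remaining part
$1\otimes t+\pi_{00}$ of $\pi$ also normalises $\mathfrak m$, so
$[t,\mathcal A]\subset\mathcal A$. The relation $\pi^2=\pi$ gives
$\pi_{11}^2-\pi_{11}=-\pi_{10}\pi_{01}\in Z$. Thus
$at+ta\in\mathcal A$, and therefore $at\in\mathcal A$, for every
off-diagonal entry $a\in\mathcal A$ of the matrix $y$. Choose the basis
of $D$ so that $\pi|_D$ has a non-zero off-diagonal entry. The
corresponding $a$ is this non-zero scalar plus a nilpotent operator,
so it is invertible in $\mathcal A$. Hence $t\in\mathcal A$ and
$\pi_{11}\in Z$. The last two conditions in \eqref{blocks} now follow
from $[\pi,X],[\pi,Y]\subset\mathfrak m$. This proves the claim, and we
conclude that
\[
e\mathcal He=Z,\qquad e\mathcal H(1-e)=X,\qquad (1-e)\mathcal He=Y.
\]

(i) An element $x$ commuting with $\mathfrak m$ commutes with $Z$ and
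$Y$, hence with $\mathcal He$. So $[x,a]\mathcal He=0$ for all
$a\in\mathcal H$. Since $\mathcal HeP=P$, we get $[x,a]=0$.

(ii) The ideal contains a non-zero subspace of the form
$\mathfrak{sl}(D)\otimes a$, $D\otimes b$ or $D^*\otimes b'$. In the
second case $b\mathcal B'\ne0$, because $\mathcal HeP=P$. In the third
case $\mathcal Bb'\ne0$, because every non-zero submodule of $P$
contains the socle. Taking a commutator, we arrive at the first case.
The set of $a\in\mathcal A$ such that $\mathfrak{sl}(D)\otimes a$ lies
in our ideal is thus a non-zero two-sided ideal $\mathcal I$ of
$\mathcal A$. Then $\End D\otimes\mathcal I=eIe$ for a non-zero ideal
$I$ of $\mathcal H$. This space contains $eJe=J$, so
$J^0\subset\mathfrak{sl}(D)\otimes\mathcal I$.
\end{proof}

Now let $V=D^\lambda$, with $\lambda$ wide and not a hook. Let $P$ be
the summand from Lemma \ref{l-choice} and $D$ its socle. Let
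$J^0_v\subset\End P_v$ be the space of traceless maps from the head to
the socle. We extend these maps by zero to the other summands of
$\bigoplus_wV_w$.

\begin{proposition}\label{p-key}
Suppose that $D$ is dense. Let $\mathfrak n$ be the Lie algebra of the
Zariski closure in $\prod_wGL(V_w)$ of a normal subgroup of $B_{N-1}$.
If $\mathfrak n$ does not commute with $H_{N-1}$ on $P_v$, then
$J^0_v\subset\mathfrak n$.
\end{proposition}

\begin{proof}
Let $\mathfrak l$ be the Lie algebra of the closure of $B_{N-1}$. A
Levi subalgebra of $\mathfrak l$ has a simple ideal $\mathfrak s$ which
maps onto $\mathfrak{sl}(D_v)$. By Lemmas \ref{l-choice} (i) and
\ref{l-indep}, $\mathfrak s$ acts by zero on all composition factors of
$\bigoplus_wV_w$ except the copies of $D_v$, and these all lie in
$P_v$. So $\mathfrak s\subset\End P_v$.

Let $\mathfrak m\subset\End P_v$ be the Lie algebra generated by the
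$B_{N-1}$-conjugates of $\mathfrak s$. It is an ideal of $\mathfrak l$
and is normalised by $\pi_1,\dots,\pi_{N-2}$. Thus Lemma
\ref{l-Peirce} applies to the image $\mathcal H$ of the Hecke algebra
in $\End P_v$.

If $\mathfrak n$ commuted with $\mathfrak s$, it would commute with all
conjugates of $\mathfrak s$, and so it would be central on $P_v$ by
part (i) of that lemma. Hence the ideal $\mathfrak n\cap\mathfrak m$ of
$\mathfrak m$, which contains $[\mathfrak n,\mathfrak s]$, does not
commute with $\mathfrak s$. By part (ii) it contains $J_v^0$.
\end{proof}

\subsection{Density of basic modules}

\begin{proposition}\label{p-dense}
Every basic module $V$ is dense. Moreover, the intersection of the
image of $B_N$ with $SU(V)$ is Zariski dense in the $\mathbb Q$-group
$SU(V)$.
\end{proposition}

\begin{proof}
Let $\mathfrak l$ be the Lie algebra of the closure of $B_N$ in
$GL(V_v)$. It is an ideal in the Lie algebra $\mathfrak p$ generated by
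$\mathfrak l$ and the $\pi_j$, and $\mathfrak p$ acts irreducibly. We
claim that $\mathfrak l$ is not scalar and that $\mathfrak p$ contains
an operator of rank one.

If $V=E$, the $\pi_j$ have rank one, and it is enough to see that the
image of $B_N$ is infinite. The vectors $v_1,v_2,v_3$ span an
irreducible $B_4$-module. For $q=e^{i\varphi}$ its invariant Hermitian
form has a tridiagonal matrix, with $2\cos(\varphi/2)$ on the diagonal
and $-1$ next to it. This form is indefinite if $\cos\varphi<0$, which
holds for some Galois conjugate of $q$ because $d\ge5$, $d\ne6$. So the
image is infinite.

If $V\ne E$, then $D$ is dense by induction on $N$. Proposition
\ref{p-key}, applied to $B_{N-1}$ itself, gives
$J_v^0\subset\mathfrak l$. This space contains operators of rank one,
and the claim follows.

An irreducible complex linear Lie algebra containing an operator of
rank one either contains $\mathfrak{sl}$ or preserves a symplectic form
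up to scalars \cite{GQS}. In the second case $V$ would be a twist of
its dual, contrary to Corollary \ref{c-basic}. So $\mathfrak p$, and
with it $\mathfrak l$, contains $\mathfrak{sl}(V_v)$. By Lemma
\ref{l-indep} the closure of $B_N$ in $\prod_vGL(V_v)$ then contains
$\prod_vSL(V_v)$, which is the second statement.
\end{proof}

\section{Arithmeticity}

We need two general theorems. The real rank of a group over $K_0$
means the sum of its ranks at all real places. It is at least $2$ for
every $K_0$-isotropic group, because $K_0\ne\mathbb Q$.

\begin{thm}\label{t-opposite}\cite{Vas,R,V2}
Let $\mathbf G$ be an absolutely almost simple group over $K_0$ of real
rank at least $2$. Let $\mathbf U^\pm$ be the unipotent radicals of two
opposite proper parabolic $K_0$-subgroups. Then any finite index
subgroups of the groups of integer points of $\mathbf U^+$ and
$\mathbf U^-$ generate an arithmetic subgroup of $\mathbf G$.
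\end{thm}

\begin{thm}\label{t-Margulis}(Margulis \cite[Chapter VIII]{Mar})
Let $\Lambda$ be an arithmetic subgroup of a semisimple
$\mathbb Q$-group $\mathbf G$, all of whose $\mathbb Q$-simple factors
have real rank at least $2$.
\begin{enumerate}
\item[(i)] If $\mathbf G$ is almost $\mathbb Q$-simple, then every
infinite normal subgroup of $\Lambda$ has finite index.
\item[(ii)] Every linear representation of $\Lambda$ in characteristic
zero agrees, on a subgroup of finite index, with an algebraic
representation of the simply connected cover of $\mathbf G$.
\end{enumerate}
\end{thm}

\subsection{Transvections}
Let $V$ be a non-degenerate Hermitian space over $K$ of dimension at
least $3$. Let $\Gamma$ be a group of integer points of $SU(V)$ which
is Zariski dense over $\mathbb Q$. We say that $\Gamma$ {\em fills} a
unipotent $\mathbb Q$-subgroup $\mathbf U$ if $\Gamma\cap\mathbf U$ is
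Zariski dense in $\mathbf U$. Equivalently, $\Gamma\cap\mathbf U$ has
finite index in the integer points of $\mathbf U$. This property passes
to $\mathbb Q$-subgroups, to $\Gamma$-conjugates, and to a unipotent
group generated by filled subgroups.

For a totally isotropic subspace $F$ let $\mathfrak z_F$ be the space
of skew-Hermitian operators with image in $F$. For an isotropic vector
$r\ne0$ put $\mathfrak z_r=\mathfrak z_{Kr}$, and let
$\mathbf Z_r=\exp\mathfrak z_r$ be the group of transvections along
$r$. Let $\mathbf U_r$ be the unipotent radical of the stabiliser of
$Kr$. Its Lie algebra consists of the operators
\[
a_x\colon y\mapsto(y,r)x-(y,x)r,\qquad x\in r^\perp ,
\]
and $\mathbf U_r/\mathbf Z_r=r^\perp/Kr$.

\begin{lemma}\label{l-transv}
If $\Gamma$ fills some $\mathbf Z_r$, then it is arithmetic.
\end{lemma}

\begin{proof}
The group $\mathbf U_r$ acts simply transitively on the set $\Omega$ of
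isotropic vectors $w$ with $(w,r)=1$. Let $\Omega'\subset\Omega$
consist of the vectors proportional to $gr$ for some $g\in\Gamma$. It
is Zariski dense in $\Omega$.

For $w\in\Omega'$ the group $\Gamma$ fills $\mathbf Z_r$ and
$\mathbf Z_w$. These are opposite unipotent subgroups of
$SU(Kr+Kw)\cong SL_2$. For $\epsilon\in K_0^\times$ let $t_w(\epsilon)$
multiply $r$ by $\epsilon$, multiply $w$ by $\epsilon^{-1}$, and fix
their orthogonal complement. By Theorem \ref{t-opposite},
$t_w(\epsilon)\in\Gamma$ for all $\epsilon$ in a finite index subgroup
of the infinite group of units of $K_0$.

Fix $w\in\Omega'$. Let $X$ be the $\mathbb Q$-span of the image of
$\Gamma\cap\mathbf U_r$ in $r^\perp/Kr$. Suppose that $u\in\mathbf U_r$
and $uw\in\Omega'$. Choose $\epsilon\ne1$ such that $t_w(\epsilon)$ and
$t_{uw}(\epsilon)$ lie in $\Gamma$. Conjugation by $t_w(\epsilon)$
multiplies $r^\perp/Kr$ by $\epsilon$, so $X$ is a vector space over
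$\mathbb Q(\epsilon)$. The element
\[
t_{uw}(\epsilon)t_w(\epsilon)^{-1}
=u\,t_w(\epsilon)u^{-1}t_w(\epsilon)^{-1}\in\Gamma\cap\mathbf U_r
\]
has image $(1-\epsilon)\bar u$, where $\bar u$ is the image of $u$.
Hence $\bar u\in X$. These vectors $\bar u$ are Zariski dense, so
$X=r^\perp/Kr$. Thus $\Gamma$ fills $\mathbf U_r$ and its conjugate
$\mathbf U_w$, and Theorem \ref{t-opposite} applies.
\end{proof}

\begin{lemma}\label{l-hyper}
Let $F$ be totally isotropic with $\dim F\ge3$, and let $\mathfrak h$
be a $K_0$-hyperplane in $\mathfrak z_F$. If $\Gamma$ fills
$\exp\mathfrak h$, then it is arithmetic.
\end{lemma}

\begin{proof}
Take $0\ne r\in F$. By Lemma \ref{l-transv} we may assume that
$\mathfrak z_r\not\subset\mathfrak h$. Then every class in $F/Kr$ has a
representative $x$ with $a_x\in\mathfrak h$.

By density there is $g\in\Gamma$ such that the pairing between $F$ and
$F'=gF$ is non-degenerate. The space $\mathfrak z_{F'\cap r^\perp}$ has
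dimension $(\dim F-1)^2>1$ over $K_0$, so it contains a non-zero
element $b$ of $g\mathfrak hg^{-1}$. We have $br=0$, and $(bx,x')$ is a
non-zero skew-Hermitian form on $F/Kr$. Choose $x\in F$ with
$(bx,x)\ne0$ and $a_x\in\mathfrak h$. Since $a_x^2=0$,
\[
[a_x,[a_x,b]]\,y=-2a_xba_xy=2(bx,x)(y,r)r .
\]
The operator $b$ is nilpotent and normalises $\mathbf U_r$. So
$\exp K_0a_x$ and $\exp K_0b$ generate a unipotent group, which is
filled by $\Gamma$. By the last formula this group contains
$\mathbf Z_r$.
\end{proof}

\subsection{From simple modules to arbitrary ones}

\begin{proposition}\label{p-rigid}
If Theorem \ref{t-main} holds for a given $N$, then so does Theorem
\ref{t-KZ}.
\end{proposition}

\begin{proof}
By Lemma \ref{l-adm} (ii) a power of each $\theta_j$ lies in
$\Gamma_0$, and $\Gamma_0$ has infinite image on every non-admissible
composition factor of $M$. By Theorems \ref{t-main} and
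\ref{t-Margulis} (i) this image has finite index in that of $B_N$. It
is therefore an arithmetic subgroup of a group isogenous to $SU(D)$,
for some non-admissible basic $D$. The space $D$ is isotropic, since it
carries a non-zero nilpotent skew-Hermitian operator $\nu_j$. So
$SU(D)$ has real rank at least $2$.

Let $\mathbf N$ be the identity component of the Zariski closure of
$\Gamma_0$, and put $\Lambda=\Gamma_0\cap\mathbf N$. Let $\mathbf R$ be
the unipotent radical of $\mathbf N$. By the above, $\mathbf N/\mathbf R$
is semisimple, its $\mathbb Q$-simple factors have real rank at least
$2$, and $\Lambda$ projects to an arithmetic subgroup of each adjoint
factor.

We claim that the image $\bar\Lambda$ of $\Lambda$ in the product of
these factors is arithmetic. Write the product as
$\mathbf G_1\times\mathbf G'$, with $\mathbf G_1$ a single factor. By
induction on the number of factors, the projection of $\bar\Lambda$ to
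$\mathbf G'$ is arithmetic. The group $\bar\Lambda\cap\mathbf G_1$ is
normal in the projection to $\mathbf G_1$. If it were finite, it would
be trivial, and $\bar\Lambda$ would be the graph of a homomorphism. By
Theorem \ref{t-Margulis} (ii) such a graph is not Zariski dense. So
$\bar\Lambda\cap\mathbf G_1$ is arithmetic by Theorem
\ref{t-Margulis} (i), and the claim follows.

Finally, let $\mathbf R'$ be the Zariski closure of
$\Lambda\cap\mathbf R$. It is normal in $\mathbf N$, and the arithmetic
group $\Lambda/(\Lambda\cap\mathbf R)$ has Zariski dense image in
$\mathbf N/\mathbf R'$. By Theorem \ref{t-Margulis} (ii) this quotient
is semisimple, so $\mathbf R'=\mathbf R$. Thus $\Lambda\cap\mathbf R$
has finite index in the integer points of $\mathbf R$, and $\Lambda$ is
arithmetic.
\end{proof}

\subsection{Hooks}\label{s-Burau}
A hook with more than one row is non-admissible exactly when $N>d$. Its
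module is a twist of an exterior power of $E$, so it is enough to treat
$V=E$. Let $\Gamma$ be the intersection of the image of $B_N$ with
$SU(V)$. By Proposition \ref{p-dense} and Lemma \ref{l-transv} we only
have to show that $\Gamma$ fills a group of transvections. For
$N\ge d+1$ the vectors $v_1,\dots,v_d$ span a non-degenerate copy of
the Burau module of $B_{d+1}$, and $H_{d+1}$ acts trivially on its
orthogonal complement. So we may assume that $N=d+1$.

By Theorem \ref{t-branch} the restriction of $V$ to $B_d$ is then
indecomposable. Its socle is a trivial module $Kr$, the vector $r$ is
isotropic, and $E'=r^\perp/Kr$ is the Burau module of $B_d$, of
dimension $d-2$. The algebra $H_{d-1}$ is semisimple. Under it $V$ is
the sum of a Burau module, isomorphic to $E'$, and two trivial modules.
The element $\theta=\theta_{d-1}$ acts on these two types of summands
by roots of unity whose ratio is $q^{\pm1}$. Thus $\theta$ has finite
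order and is not scalar on $V$, but it is scalar on each of $Kr$, $E'$
and $V/r^\perp$.

By indecomposability some $g\in B_d$ does not commute with $\theta$ on
$V$. Then $u=g\theta g^{-1}\theta^{-1}$ is a non-trivial element of
$\mathbf U_r$. It does not lie in $\mathbf Z_r$, since otherwise it
would commute with $\theta$ and $u\theta$ would have infinite order.
Hence the image of $\Gamma\cap\mathbf U_r$ in $E'$ spans a non-zero
$\mathbb Q$-subspace. This subspace is invariant under a finite index
subgroup of $B_d$, hence under $SU(E')$ by Proposition \ref{p-dense}.
As $E'$ is irreducible over $\mathbb Q$ under this group, the subspace
is all of $E'$. Taking commutators, we see that $\Gamma$ fills
$\mathbf Z_r$.

\subsection{The induction step}
We can now prove Theorem \ref{t-main}, and with it Theorem \ref{t-KZ},
by induction on $N$. For $N\le d$ all diagrams are admissible, and the
hooks have just been treated. So let $V=D^\lambda$, where $\lambda$ is
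neither admissible nor a hook. Let $\Gamma$ be the intersection of the
image of $B_N$ with $SU(V)$. It is Zariski dense by Proposition
\ref{p-dense}. Let $P$ be the summand from Lemma \ref{l-choice} and $D$
its socle, which is basic and hence dense.

Let $\Gamma_0$ be the group attached in Theorem \ref{t-KZ} to the
restriction of $V$ to $H_{N-1}$, and let $\mathbf N$ be its Zariski
closure. By the induction hypothesis and Proposition \ref{p-rigid},
$\Gamma_0$ is arithmetic. Therefore {\em $\Gamma$ fills every unipotent
$\mathbb Q$-subgroup of $\mathbf N$.}

The Lie algebra of $\mathbf N$ contains all $\nu_j$ with $j<N$, by
Lemma \ref{l-adm} (ii). By Lemma \ref{l-choice} (ii) one of them does
not commute with $H_{N-1}$ on $P$. So by Proposition \ref{p-key} the
complexification of this Lie algebra contains $\bigoplus_vJ^0_v$. There
are two cases.

If $P=D$, this means that $\mathbf N$ contains $SU(D)$, acting
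trivially on $D^\perp$. Some $\nu_j$ is non-zero on $D$, so $D$
contains an isotropic vector $r\ne0$. Then $\Gamma$ fills
$\mathbf Z_r$, and it is arithmetic by Lemma \ref{l-transv}.

If $P\ne D$, then $D\subset\rad P=D^\perp\cap P$, so $D$ is totally
isotropic. The complexification of $\mathfrak z_D$ is the sum over $v$
of the spaces $J_v$ of all maps from the head of $P_v$ to its socle.
The traceless maps form the only $B_{N-1}$-invariant hyperplane in
$J_v$, so they are preserved by taking Hermitian adjoints. Hence
$\bigoplus_vJ_v^0$ is the complexification of a $K_0$-hyperplane
$\mathfrak h\subset\mathfrak z_D$. The group $\Gamma$ fills
$\exp\mathfrak h$, and $\dim D\ge3$. So $\Gamma$ is arithmetic by Lemma
\ref{l-hyper}. This completes the proof of Theorems \ref{t-main} and
\ref{t-KZ}. \qed

\medskip

\noindent{\bf Example.} Let $m=1/5$, $N=8$ and $\lambda=(6,2)$. The KZ
equation has rank $20$ and irreducible monodromy. The restriction to
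$B_7$ is indecomposable. Its head and socle are the $6$-dimensional
Burau module, and between them lies the $8$-dimensional space of
conformal blocks $D^{(5,2)}$. The braids acting trivially on
$D^{(5,2)}$ give a lattice of traceless maps from the head to the
socle. The monodromy group is commensurable with the special unitary
group of a Hermitian lattice of rank $20$ over
$\mathbb Z[e^{2\pi i/5}]$.

\medskip

\noindent{\bf Remark.} Tensoring with the sign representation and
replacing $m$ by $-m$, as in \cite{FV}, changes the monodromy only by a
character. So the results also hold for diagrams with at most $n$
columns. The condition $d>2n$ keeps self-dual modules out of the
induction, and $d\ne6$ ensures that $K_0$ has infinitely many units. We
have not treated the diagrams with both many rows and many columns,
where symplectic and orthogonal groups appear. On the conformal blocks
all $\theta_j$ have finite order, and our method gives no unipotent
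elements there.

\end{document}
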